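\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\hch}{\widehat{ch}_2}
\newcommand{\tom}{\widetilde\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Admissible metrics on normal K\"ahler spaces]{Local Chern classes, Bott-Chern forms, and admissible metrics on normal K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

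\begin{abstract}
We determine the second Chern character current of an admissible metric on a reflexive sheaf over an arbitrary compact normal K\"ahler space. It differs from the Chern current of a resolution by a $dd^c$-exact term and an analytic cycle whose multiplicities are rational and algebraically defined. The key algebraic fact is that a vector bundle on a resolution of a normal surface singularity has, after a finite cover, a unique extension that is numerically flat along the exceptional curve. This proves the conjecture of Wahl and Langer on local second Chern classes. As consequences we compute the Yang-Mills energy of singular Hermitian-Einstein metrics and characterize flat sheaves numerically, with no hypothesis on the singularities beyond normality.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about Chern-Weil theory on singular spaces. Given a reflexive sheaf on a normal K\"ahler space and a metric of finite Yang-Mills energy on its regular part, we ask what the curvature integral for the second Chern class computes. We show that it computes a canonical rational homology class. The part of the Chern class of a resolution that disappears into the singularities is a cycle determined by the sheaf theory alone. The question has an analytic and an algebraic history, and we recall both.

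Following Bando and Siu \cite{BS}, a metric on the regular part of a reflexive sheaf is \emph{admissible} if its curvature is square integrable and its Hermitian-Einstein tensor is bounded. On a K\"ahler manifold, Sibley and Wentworth \cite{SW} proved a singular Bott-Chern formula for such metrics. They used it to identify the analytic multiplicities of the bubbling locus of the Yang-Mills flow with algebraic ones. On a normal space, admissible Hermitian-Einstein metrics exist on stable sheaves by work of Chen and Wentworth \cite{CW}, Chen \cite{Chen}, and Cao, Graf, Naumann, P\u aun, Peternell and Wu \cite{CGN}. Chen bounds their energy from above by the discriminant on any resolution. For klt spaces there are orbifold Chern classes, with Bogomolov-Gieseker inequalities and flatness criteria \cite{GKP,LT,GP,Ou}. That theory rests on the fact that the singularities are quotients in codimension two. A general normal space has no such local uniformization, and its metric may collapse along the singular set, so Uhlenbeck's gauge fixing is not available either.

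Algebraically, the difficulty is already present on surfaces. Let $\pi:(Y,D)\to(X,x)$ resolve a normal surface singularity, and let $V$ be a bundle of rank $r$ on $Y$. Following Mumford \cite{Mum}, let $c_1(x,V)$ be the $\Q$-divisor supported on $D$ that has the same degree as $V$ on each component. Wahl \cite{Wahl} in rank two, and Langer \cite{La00} in general, defined
\begin{equation}\label{eqn:c2}
c_2(x,V)=\inf\ \frac1{\deg g}\sum_{i<j}c_1(x',L_i)\cdot c_1(x',L_j).
\end{equation}
Here $g:Y'\to Y$ runs over generically finite covers, and the $L_i$ are the quotients of a complete flag of subbundles of $g^*V$. A priori this is only a real number. They conjectured that it governs the growth on symmetric powers of
\[
\chi_x(V)=\dim H^0(Y-D,V)/H^0(Y,V)+\dim H^1(Y,V).
\]
Langer proved one inequality in rank two, and the conjecture for quotient singularities and some others \cite{La00}. In positive characteristic he found a substitute that uses the Frobenius map \cite{La25}. To our knowledge, both the conjecture and the rationality of \eqref{eqn:c2} have remained open.

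Now let $(X,\omega)$ be a compact normal K\"ahler space of dimension $n\ge2$, and let $\F$ be reflexive of rank $r$. A \emph{model} of $\F$ consists of:
\begin{itemize}
\item an analytic set $Z\subset X$ of codimension $\geq2$, off which $X$ is smooth and $\F$ is locally free;
\item a projective resolution $\pi:Y\to X$, an isomorphism off $Z$, such that $D=\pi^{-1}(Z)$ is a simple normal crossing divisor;
\item a vector bundle $V\to Y$ identified with $\F$ on $Y-D$.
\end{itemize}
Models exist by Hironaka's theorem. Let $Z_j$ be the codimension $2$ components of $Z$. For a bundle $G\to Y$, let $\chi_j(G)$ be the sum of the multiplicities (generic lengths) along $Z_j$ of $(\pi_*G)^{**}/\pi_*G$ and of $R^1\pi_*G$. Define the \emph{algebraic multiplicity}
\begin{equation}\label{eqn:mult}
m_j(V)=\lim_{k\to\infty}\frac{(2r+1)!}{2k^{2r+1}}\,\chi_j\bigl(S^k(V\oplus V^*)\bigr).
\end{equation}
A bundle is \emph{numerically flat} along a curve with smooth components if it is semistable of degree zero on each component. Our main result is the following.

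\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a compact normal K\"ahler space and $V$ a model of a reflexive sheaf $\F$. Then:
\begin{enumerate}[(1)]
\item The limit \eqref{eqn:mult} exists and is a nonnegative rational number. It vanishes if and only if $V$ is numerically flat along almost every fiber of $\pi$ over $Z_j$. The class
\[
\hch(\F)=\pi_*ch_2(V)+\sum_jm_j(V)[Z_j]\in H_{2n-4}(X,\Q)
\]
does not depend on the model.
\item Let $h$ be an admissible metric on $\F$, smooth off $Z$, and let $h_0$ be a smooth metric on $V$. There is an integrable $(1,1)$-form $\Psi$, smooth off $Z$, such that as currents on $X$,
\begin{equation}\label{eqn:main}
ch_2(\F,h)-\pi_*ch_2(V,h_0)=\sum_jm_j(V)\,Z_j+dd^c\Psi .
\end{equation}
In particular, $ch_2(\F,h)$ is closed and represents $\hch(\F)$.
\item Let $h_i$ be smooth metrics on $V$ that converge to $h$ in $C^2_{loc}(Y-D)$. For almost every small transverse slice $\Sigma$ to $Z_j$, and every cut-off function $f$ on $\Sigma$ equal to $1$ near $Z_j$,
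\[
\lim_{i\to\infty}\int_{\Sigma-Z} f\,\bigl(ch_2(h)-ch_2(h_i)\bigr)=m_j(V).
\]
\end{enumerate}
\end{theorem}

Item (3) says that the analytic multiplicity of the curvature concentrating along $Z_j$ equals the algebraic one. The slices are described in Section \ref{sec:slice}. The algebraic input to the theorem is a higher rank version of Mumford's pull-back, which also settles the questions above.

\begin{theorem}\label{thm:wahl}
Let $(Y,D)\to(X,x)$ be a resolution of a normal surface germ with $D$ simple normal crossing, and let $V\to Y$ be a bundle of rank $r$. Then:
\begin{enumerate}[(1)]
\item There is a finite cover $g:(Y',D')\to(Y,D)$ such that $g^*V|_{Y'-D'}$ extends to a bundle on $Y'$ that is numerically flat along $D'$. On a given cover such an extension is unique.
\item The number $c_2(x,V)$ is rational.
\item $\displaystyle\chi_x(S^kV)=-\frac{k^{r+1}}{(r+1)!}\bigl(c_1(x,V)^2-c_2(x,V)\bigr)+O(k^r)$.
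\end{enumerate}
\end{theorem}

Set $\widehat\Delta(\F)=2\,\hch(\det\F)-2r\,\hch(\F)$. On a manifold this is the discriminant $2rc_2-(r-1)c_1^2$.

\begin{corollary}\label{cor:main}
Let $\F$ be a reflexive sheaf on a compact normal K\"ahler space.
\begin{enumerate}[(1)]
\item A filtration of $\F$ by saturated subsheaves determines an effective rational cycle $\sum n_jZ_j$ representing $\hch(\Gr(\F)^{**})-\hch(\F)$. If $h$ and $h'$ are admissible metrics on $\F$ and $\Gr(\F)^{**}$, then $ch_2(h')-ch_2(h)-\sum n_jZ_j$ is $dd^c$-exact.
\item Suppose $\F$ is semistable. Take a Seshadri filtration, and let $\Theta^\circ$ be the trace-free curvature of the admissible Hermitian-Einstein metric on $\Gr(\F)^{**}$. With a dimensional constant $c_n>0$,
\[
\widehat\Delta(\F)\cdot[\omega]^{n-2}=rc_n\int_X|\Theta^\circ|^2\omega^n+2r\sum_jn_j\int_{Z_j}\omega^{n-2}\ \geq0 .
\]
\item Suppose $\F$ is polystable of degree zero. Then $\F|_{X_{reg}}$ comes from a unitary representation of $\pi_1(X_{reg})$ if and only if $\hch(\F)\cdot[\omega]^{n-2}=0$.
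\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item When $X$ is smooth and $\F$ is locally free, Corollary \ref{cor:main} (1) is the Bott-Chern formula of \cite{SW}. We do not study the Yang-Mills flow itself on singular spaces.
\item At a quotient singularity the flat extension comes from the local uniformization. So for klt spaces $\hch$ is the orbifold Chern character.
\item Several ideas are borrowed. Improving an extension by elementary modifications goes back to Langton \cite{Langton}, and Chen and Sun \cite{CS} used it on the blow-up of a smooth point. Formula \eqref{eqn:Q} is the usual one for parabolic bundles \cite{Moc}. The positivity in \eqref{eqn:bc} is the convexity of Donaldson's functional \cite{Don85}. Lemma \ref{lem:moderate} adapts an argument of \cite{BS}, and Lemma \ref{lem:dirichlet} is a local form of the energy bound in \cite{Chen}. Computing multiplicities on slices follows \cite{SW}.
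\end{enumerate}
\end{remark}

Section 2 collects what we need about admissible metrics and Bott-Chern forms. In Section 3 we prove Theorem \ref{thm:wahl} by maximizing $ch_2$ over all extensions on all covers. In Section 4 we show that every moderate metric of finite energy on a surface germ realizes this maximum. Section 5 reduces the general case to surfaces.

\section{Preliminaries}

\subsection{Admissible metrics}

Smooth forms and K\"ahler forms on $X$ are local restrictions of such forms under embeddings in $\C^M$. We write
\[
dd^c=\tfrac{\sqrt{-1}}{2\pi}\partial\bar\partial,\qquad \Theta_h=\tfrac{\sqrt{-1}}{2\pi}F_h,\qquad ch_2(h)=\tfrac12\tr\Theta_h^2 .
\]
A smooth metric $h$ on $\F|_{X-Z}$ is admissible if $|\Theta_h|\in L^2$ and $|\Lambda_\omega\Theta_h|\in L^\infty$. The degree of $\F$ is $c_1(V)\cdot\pi^*[\omega]^{n-1}$. The following result is used only for Corollary \ref{cor:main}.

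\begin{theorem}[Chen \cite{Chen}]\label{thm:chen}
A polystable reflexive sheaf on a compact normal K\"ahler space has an admissible metric with $\Lambda_\omega\Theta_h=\lambda\,\mathbf I$, where $\lambda$ is a positive multiple of the slope.
\end{theorem}

In a local embedding, let $\delta$ be the Euclidean distance to $Z$. By Lelong's volume bounds, $Z$ is covered by $O(\epsilon^{4-2n})$ balls of radius $\epsilon$, each meeting $X$ in volume $O(\epsilon^{2n})$. Mollifying in $\C^M$ gives functions $0\le\theta_\epsilon\le1$ that vanish near $Z$ and equal $1$ on $\{\delta\ge\epsilon\}$, with
\begin{equation}\label{eqn:cutoff}
|d\theta_\epsilon|^2+|dd^c\theta_\epsilon|\le C\epsilon^{-2},\qquad \operatorname{vol}(X\cap\{\delta<\epsilon\})\le C\epsilon^4 .
\end{equation}
We call $h$ \emph{moderate} if locally $|\log(h_0^{-1}h)|\le C(1+|\log\delta|)$ for a smooth metric $h_0$ on $V$. If $\tau$ is a local equation of $D$, then $1+|\log\delta|$ is comparable to $1+|\log|\tau||$. Since $(\pi_*V)^{**}=\F$, sections of $V$ on $Y-D$ are meromorphic along $D$. Hence two models on $Y$ are meromorphically isomorphic, and the condition does not depend on $V$.

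\begin{lemma}\label{lem:moderate}
Admissible metrics are moderate.
\end{lemma}

\begin{proof}
By the Nullstellensatz, a power of $\tau$ multiplies a local frame of $V$ into the span of local generators of $\F$, and similarly for the duals. So it suffices to show that a local section $\sigma$ of $\F$ or $\F^*$ has locally bounded norm. Work near a point of $Z$, placed at $0\in\C^M$. On $X-Z$, the function $v=\log(1+|\sigma|_h^2)$ satisfies
\[
dd^cv\ge-C|\Theta_h|\,\omega,\qquad \Delta_\omega v\ge-C .
\]
Choose linear coordinates such that $0$ is isolated in $Z\cap p^{-1}(0)$ for each coordinate projection $p:\C^M\to\C^{n-1}$. For small $R$ and all $w$ near $0$, we have a uniform bound $v\le C_1$ near the boundary of $C_w=X\cap p^{-1}(w)\cap\{|z|<R\}$. For almost every $w$, $C_w$ is a smooth curve missing $Z$.

Let $\phi=\max(v-C_1,0)$, and take $L^2$-norms on $C_w$ with the Euclidean metric. The identity $\Delta|z|^2=4$ gives $\|\phi\|\le R\|d\phi\|$. The first inequality for $v$ gives $\|d\phi\|^2\le C\|\phi\|\,\|\Theta_h\|$. Thus $\|\phi\|^2\le C\|\Theta_h\|^2$. Integrating in $w$ and summing over $p$, we find $v\in L^2$ near $0$.

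By \eqref{eqn:cutoff} we now have $\epsilon^{-2}\int_{\delta<\epsilon}v\,\omega^n\to0$. Therefore $\Delta_\omega v\ge-C$ holds weakly against all ambient test functions. The mean value inequality on minimal submanifolds \cite{MS} uses only such test functions, and it bounds $v$.
\end{proof}

\subsection{Bott-Chern forms}

Let $h'$ and $h=h'e^s$ be metrics on a holomorphic bundle, and put $h_t=h'e^{ts}$. The form $\gamma_t=\frac{\sqrt{-1}}{2\pi}\tr(\partial_{h_t}s\wedge\bar\partial s)$ is semipositive. From $\frac d{dt}F_{h_t}=\bar\partial\partial_{h_t}s$ and the Bianchi identity,
\[
\tfrac d{dt}ch_2(h_t)=-dd^c\tr(s\Theta_{h_t}),\qquad \tfrac d{dt}\tr(s\Theta_{h_t})=\gamma_t-\tfrac12dd^c|s|^2 .
\]
Set $P=\int_0^1(1-t)\gamma_t\,dt$. Integration gives
\begin{gather}
ch_2(h)-ch_2(h')=dd^c\Psi(h,h'),\qquad \Psi(h,h')=-\tr(s\Theta_{h'})-P,\label{eqn:bc}\\
0\le P\le\tr\bigl(s(\Theta_h-\Theta_{h'})\bigr)+\tfrac12dd^c|s|^2 .\label{eqn:P}
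\end{gather}

\begin{lemma}\label{lem:mass}
If $h$ is moderate and $|\Theta_h|\in L^2$, then $\Psi=\Psi(h,h_0)$ is locally integrable on $X$. If $n=2$, then $\int_{\delta<\epsilon}|\Psi|\,\omega^2=O(\epsilon^2\log^2\epsilon)$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be a test function. Integrate \eqref{eqn:P} against $f\theta_\epsilon\,\omega^{n-1}$ and let $\epsilon\to0$. By \eqref{eqn:cutoff} the terms with derivatives of $\theta_\epsilon$ disappear, so
\[
\int f|\Psi|\,\omega^n\le C\int\Bigl(f|s|\bigl(|\Theta_h|+|\Theta_{h_0}|\bigr)+|s|^2|dd^cf|\Bigr)\omega^n .
\]
If $\tom$ is a K\"ahler form on $Y$, then $|\Theta_{h_0}|\,\omega^n\le C\,\tom\wedge\pi^*\omega^{n-1}$. So the right side is finite. For $n=2$ take $f=1-\theta_{C\epsilon}$. The closed positive current $\pi_*\tom$ has mass $O(\epsilon^2)$ in a ball of radius $\epsilon$, and summing over dyadic annuli gives the estimate.
\end{proof}

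\subsection{Residues on surface germs}\label{sec:germs}

In this subsection and in Sections 3 and 4, $(X,x)$ is a normal surface germ and $D=\pi^{-1}(x)=\sum D_i$ has simple normal crossings. Representatives are shrunk as needed. The intersection form on $D$ is negative definite, so there is a divisor $A=\sum b_iD_i$ with $b_i>0$ and $A\cdot D_i<0$ for all $i$. There is then a function $\varphi$, locally equal to $\sum b_i\log|\tau_i|^2$ plus a smooth function, such that
\begin{equation}\label{eqn:phi}
dd^c\varphi=\tom+A,\qquad \tom\ \text{K\"ahler on }Y .
\end{equation}
Here $\tau_i$ is a local equation of $D_i$. We abbreviate $c_1(x,V)$ to $c(V)$.

A \emph{cover} is a proper map $g:Y'\to Y$ of degree $d_g$, finite over $Y-D$, with $Y'$ smooth and $D'=g^{-1}(D)$ a connected simple normal crossing curve. Then $Y'$ resolves a normal germ $(X',x')$. Any two covers are dominated by a third. An \emph{extension} of $V$ is a bundle $W\to Y$ identified with $V$ off $D$. We say \emph{flat} for numerically flat along $D$. Flatness is preserved by covers, duals, sums, tensor products and symmetric powers.

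Let $h,h'$ be metrics on $V|_{Y-D}$ whose forms $ch_2$ are integrable. For a compactly supported function $f$ equal to $1$ near $D$, set
\begin{equation}\label{eqn:res}
\res(h,h')=\int f\bigl(ch_2(h)-ch_2(h')\bigr)-\int\Psi(h,h')\wedge dd^cf .
\end{equation}
By \eqref{eqn:bc} this does not depend on $f$, so it depends only on the germs of the metrics along $D$. We may thus alter $h$ so that $h=h'$ outside a compact set, and then $\res(h,h')=\int(ch_2(h)-ch_2(h'))$. It follows that $\res(h,h'')=\res(h,h')+\res(h',h'')$, and that pulling back by a cover multiplies $\res$ by $d_g$.

If $h$ and $h'$ are smooth on $W$ and $V$, we write $ch_2(W|V)$ for the residue. It is the integral of the Chern character of the difference class $W-V\in K(Y,Y-D)$. It therefore has the following standard properties.
\begin{enumerate}[(a)]
\item If $V\subset W$, and $W/V$ is a bundle $R$ of rank $\rho$ on a smooth curve $C\subset D$, then $ch_2(W|V)=\deg R-\frac\rho2C^2$. Any two extensions are joined by a chain of such steps and their inverses. In particular $ch_2(W|V)\in\frac12\Z$.
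\item If $V$ and $W$ have filtrations by subbundles that agree off $D$, then $ch_2(W|V)=ch_2(\gr W|\gr V)$.
\item For line bundles, $ch_2(L'|L)=\frac12\bigl(c(L')^2-c(L)^2\bigr)$.
\end{enumerate}
A filtration of $V$ by subbundles gives a meromorphic section of a flag bundle of $W$. So after blowing up points over $D$, it induces a filtration of $W$ by subbundles.

\section{Numerically flat extensions}

\subsection{Statement of results}

Define
\begin{equation}\label{eqn:m}
m(V)=\sup\ d_g^{-1}\,ch_2(W|g^*V)\ \ge0,
\end{equation}
where $g$ runs over all covers and $W$ over all extensions of $g^*V$. Suppose $g^*V$ has a complete flag with quotients $L_j$. Such flags exist, since a meromorphic flag can be resolved. Passing to a common cover and using (b), (c) and negative definiteness, we get
\begin{equation}\label{eqn:flag}
m(V)\le-\frac1{2d_g}\sum_jc(L_j)^2 .
\end{equation}
In particular $m(V)$ is finite. Theorem \ref{thm:wahl} rests on the next two results.

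\begin{proposition}\label{prop:flat}
There are a finite cover $g$, a flat extension $W'$ of $g^*V$, and an extension $W$ of $V$ on $Y$ itself, such that
\[
ch_2(W|V)\ge d_g^{-1}ch_2(W'|g^*V)-C\rank V .
\]
The constant $C$ depends only on $Y$. If $m(V)=0$, then $V$ is flat.
\end{proposition}

\begin{proposition}\label{prop:rr}
\begin{enumerate}[(1)]
\item If $G$ is flat, then $\chi_x(G)\le C\rank G$, where $C$ depends only on $Y$.
\item If $W$ is an extension of $V$, then
\[
\chi_x(S^kV)-\chi_x(S^kW)=\frac{k^{r+1}}{(r+1)!}\bigl(ch_2(W|V)+ch_2(\det W|\det V)\bigr)+O(k^r).
\]
\item If $g$ is a finite cover, then $\chi_{x'}(S^kg^*V)=d_g\,\chi_x(S^kV)+O(k^r)$.
\end{enumerate}
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:wahl}]
Existence in (1) is part of Proposition \ref{prop:flat}. Let $W_1,W_2$ be flat extensions on the same surface. The identity is a meromorphic section of the flat bundle $W_1^*\otimes W_2$. Let $B$ be the exceptional divisor whose coefficients are its pole orders. The section is nonzero in $(W_1^*\otimes W_2)(B)$ along every component, so $B$ has nonnegative degree on every component. Negative definiteness gives $B\le0$. The identity is therefore holomorphic, and by symmetry so is its inverse.

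Next we claim that any flat extension $W'$, on any cover, attains the supremum:
\begin{equation}\label{eqn:attained}
m(V)=d_g^{-1}ch_2(W'|g^*V).
\end{equation}
Let $W''$ be another extension, which we may assume lives on the same cover. Apply Proposition \ref{prop:rr} (1) and (2) to $W'\oplus W'^*$ and $W''\oplus W''^*$. This gives
\[
0\le\chi_{x'}\bigl(S^k(W''\oplus W''^*)\bigr)=-\frac{2k^{2r+1}}{(2r+1)!}\,ch_2(W''|W')+O(k^{2r}).
\]
Hence $ch_2(W''|W')\le0$, which proves the claim. In particular $m(V)\in\Q$.

Take $g$ and $W'$ from Proposition \ref{prop:flat}. Since $c(\det W')=0$, property (c) and the three parts of Proposition \ref{prop:rr} give
\begin{equation}\label{eqn:asympt}
\chi_x(S^kV)=\frac{k^{r+1}}{(r+1)!}\bigl(m(V)-\tfrac12c(V)^2\bigr)+O(k^r).
\end{equation}
So (2) and (3) will follow from
\begin{equation}\label{eqn:c2m}
c_2(x,V)=m(V)+\tfrac12c(V)^2 .
\end{equation}
By \eqref{eqn:c2}, this says that $m(V)$ is the infimum of the right side of \eqref{eqn:flag}. By (b), (c) and \eqref{eqn:attained}, it suffices to find covers of $Y'$, of degree $d$, on which $W'$ has complete flags with $d^{-1}\sum c(L_j)^2$ arbitrarily small.

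We may assume $r\ge2$. Let $\Phi\to Y'$ be the bundle of complete flags in $W'$, of relative dimension $e$, with tautological quotients $L_j$. Let $\Phi_i$ be its restriction to a component $D'_i$. Choose a combination $\lambda$ of the $L_j$ that is ample on the fibers. It is nef on $\Phi_i$ because $W'$ is flat. If $H$ is ample on $D'$, then $\lambda+\epsilon H$ is ample over $X'$ for each rational $\epsilon>0$.

Let $Y''$ be the intersection of $e$ general members of a large multiple of $\lambda+\epsilon H$. By Bertini's theorem, $Y''\to Y'$ is a cover in which each $D'_i$ pulls back to a smooth irreducible curve $D''_i$. The intersection matrix of the $D_i''$ is thus $d$ times that of the $D_i'$. The number $L_j\lambda^e\cdot\Phi_i$ is a multiple of $\deg W'|_{D_i'}=0$, so $L_j\cdot D''_i=O(\epsilon d)$. Therefore $c(L_j)^2=O(\epsilon^2d)$, as required.
\end{proof}

\begin{remark}\label{rem:tensor}
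By \eqref{eqn:attained}, $m$ behaves like $ch_2$ under tensor operations. We will use $m(V\oplus V^*)=2m(V)$. For $E=V\oplus V^*$ we will also use $m(E^{\otimes k})=k(2r)^{k-1}m(E)$. As an example, let $X$ be the cone over a curve with a polarization of degree $e$. Let $V$ be pulled back from a bundle on the curve with Harder-Narasimhan slopes $\mu_j$ and ranks $r_j$. Then $m(V)=\sum r_j\mu_j^2/2e$.
\end{remark}

\subsection{Proof of Proposition \ref{prop:flat}}

For each $N$, Kawamata's construction \cite[Thm.\ 1-1-1]{KMM} gives a finite Galois cover $g:Y_N\to Y$ with $g^*D_i=ND_i'$. Each $D'_i$ is smooth, though possibly disconnected. The construction uses only Bertini's theorem for a relatively very ample system, so it applies to germs. Write $d=d_g$. Then $D_i'\to D_i$ has degree $d/N$, and $(D_i')^2=dD_i^2/N^2$.

A \emph{flagged extension} is an extension $W$ of $V$ together with flags of subbundles
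\[
0=W^i_0\subset\dots\subset W^i_{\ell_i}=W|_{D_i}.
\]
Let $G^i_t=W^i_t/W^i_{t-1}$ have rank $r^i_t>0$. Near any point, $W$ has a frame $e_1,\dots,e_r$ adapted to the flags on the one or two components through that point. Let $t_i(\nu)$ be the first step of the $i$-th flag that contains $e_\nu$. At a node $y\in D_i\cap D_j$, let $n^y_{tu}$ be the number of $\nu$ with $t_i(\nu)=t$ and $t_j(\nu)=u$.

Let $\Pi$ be the polyhedron of real \emph{weights} $a=(a^i_t)$ with
\[
a^i_1\ge\dots\ge a^i_{\ell_i}\ge a^i_1-1 .
\]
Suppose $a\in\Pi$ has entries in $\frac1N\Z$, and let $z_i$ be a local equation of $D_i'$. The frames
\[
\prod_iz_i^{-Na^i_{t_i(\nu)}}\,g^*e_\nu
\]
define a Galois invariant extension $W(a)$ of $g^*V$. The inequalities defining $\Pi$ make the transition matrices holomorphic.

Conversely, every invariant extension has this form, with $1>a^i_1>\dots>a^i_{\ell_i}\ge0$ (cf.\ \cite{Bis}). Indeed, let $W$ be its invariant direct image. At a general point of $D_i'$, a basis of eigenvectors for the inertia group gives the flag and the weights. Two extensions that agree in codimension one are equal.

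We claim that $d^{-1}ch_2(W(a)|g^*V)$ is the value of the polynomial
\begin{equation}\label{eqn:Q}
\begin{split}
Q(a)&=ch_2(W|V)+\sum_{i,t}a^i_t\deg G^i_t+q(a),\\
q(a)&=\tfrac12\sum_{i,t}r^i_t(a^i_t)^2D_i^2+\sum_{\text{nodes }y}\ \sum_{t,u}n^y_{tu}\,a^i_ta^j_u .
\end{split}
\end{equation}
This is clear for $a=0$. Raising $a^i_t$ by $1/N$ within $\Pi$ enlarges $W(a)$ by a bundle $R$ of rank $r^i_t$ on $D_i'$. The frames show that
\[
\deg R=\frac dN\Bigl(\deg G^i_t+r^i_t\bigl(a^i_t+\tfrac1N\bigr)D_i^2+\sum_{y\in D_i}\sum_un^y_{tu}a^j_u\Bigr).
\]
By (a), both sides of the claim change by the same amount. All points of $\Pi$ with denominator $N$ are connected by such moves, so the claim follows.

Let $m_N$ be the maximum of $Q(a)$ over all flagged extensions and all weights with denominator $N$. It exists because the values lie in $\frac1{2N^2}\Z$ and are at most $m(V)$. Choose a maximizer with strictly decreasing weights $a_N$ in $[0,1)$. Each weight can be moved by $\pm1/N$ without leaving $\Pi$, so maximality gives
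\begin{equation}\label{eqn:gradient}
\Bigl|\frac{\partial Q}{\partial a^i_t}(a_N)\Bigr|\le\frac{r|D_i^2|}{2N}.
\end{equation}

\emph{Only finitely many polynomials $Q$ arise from these maximizers.} There are finitely many possibilities for the $\ell_i$ and for $q$. The integers $\deg G^i_t$ are bounded by \eqref{eqn:gradient}. The constant term lies in $\frac12\Z$, and it is bounded because $0\le m_N\le m(V)$.

Now let $N$ run through the factorials, so that $m_N$ increases to $m_\infty=\sup_Nm_N$. Along a subsequence, $Q$ is a single polynomial and the $a_N$ converge. Fix one flagged extension $W$ with this polynomial. The limit of the $a_N$ is a critical point of $Q$ with value $m_\infty$. The critical points of $Q$ in $\Pi$ with entries in $[0,1]$ therefore form a nonempty rational polytope on which $Q=m_\infty$. Choose a rational point $a$ in it. Since $a$ is critical,
\[
ch_2(W|V)=Q(0)=Q(a)+q(a)\ge m_\infty-Cr .
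\]

It remains to show that $W(a)$ is flat. Let $N$ be any multiple of the denominators of $a$. Then $W(a)$ maximizes $ch_2$ among the invariant extensions on $Y_N$. The last Harder-Narasimhan quotients of $W(a)$ on the components of $D_i'$ form an invariant quotient bundle $R$, of rank $\rho$ say. The kernel of $W(a)\to R$ is an invariant extension, so (a) gives $\deg R\ge\frac\rho2(D_i')^2$.

Let $\bar\mu_{min}$ and $\bar\mu_{max}$ be the extreme Harder-Narasimhan slopes of $W(a)$ on a component of $D_i'$, divided by the degree of that component over $D_i$. We have shown the first of the inequalities
\[
\frac{D_i^2}{2N}\le\bar\mu_{min}\le\bar\mu_{max}\le-\frac{D_i^2}{2N}.
\]
The last follows by duality. The bundles $W(a)$ for different $N$ agree on a common cover, and normalized slopes are unchanged by finite pull-back. Hence $\bar\mu_{min}$ and $\bar\mu_{max}$ do not depend on $N$, and both vanish. So $W'=W(a)$ is flat.

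If $m(V)=0$, then $g^*V$ is a maximizer on every $Y_N$. The same argument shows that $V$ is flat. \qed

\subsection{Proof of Proposition \ref{prop:rr}}

(1) Choose divisors $0=B_0<B_1<\cdots$ with $B_{j+1}=B_j+D_{i(j)}$, running periodically through the multiples of $A$. The two terms of $\chi_x(G)$ are at most
\[
\sum_jh^0\bigl(G(B_{j+1})|_{D_{i(j)}}\bigr)\quad\text{and}\quad\sum_jh^1\bigl(G(-B_j)|_{D_{i(j)}}\bigr).
\]
The second bound uses the theorem on formal functions. All these restrictions are semistable, and $B_j\cdot D_i\to-\infty$. So only a bounded number of terms are nonzero, and each is at most $C\rank G$.

(2) If $G\subset G'$ are extensions of one another, the cohomology sequence gives $\chi_x(G)-\chi_x(G')=\chi(G'/G)$. By Riemann-Roch on the curves $D_i$ and the chains in (a), any two extensions satisfy
\[
\chi_x(G)-\chi_x(G')=\int_Y\bigl(ch(G')-ch(G)\bigr)\,Td(Y).
\]
The integral is computed with metrics that agree outside a compact set. Apply this to $S^kV$ and $S^kW$. As polynomials in the Chern forms, $c_1(S^kV)=O(k^r)$ and
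\[
ch_2(S^kV)=\frac{k^{r+1}}{(r+1)!}\bigl(ch_2(V)+\tfrac12c_1(V)^2\bigr)+O(k^r).
\]
This gives (2).

(3) We have $\chi_{x'}(S^kg^*V)=\chi_x(S^kV\otimes g_*\Oc_{Y'})$. There are injective sheaf maps in both directions between the bundles $g_*\Oc_{Y'}$ and $\Oc_Y^{\oplus d_g}$. Let $E_1\to E_2$ be either one. Its cokernel $T$ is supported on a curve; let $T_D\subset T$ be the subsheaf of sections supported on $D$. Write $\ell$ for the first term of $\chi_x$, and $S=S^kV$. Then
\begin{align*}
h^1(S\otimes E_2)&\le h^1(S\otimes E_1)+h^1(S\otimes T),\\
\ell(S\otimes E_1)&\le\ell(S\otimes E_2)+h^0(S\otimes T_D).
\end{align*}
Noncompact components of the support of $T$ are Stein and contribute nothing to $h^1$. On a compact curve, the cohomology of $S^kV$ twisted by a fixed sheaf has dimension $O(k^r)$. So both error terms are $O(k^r)$. Using both injections gives (3). \qed

\section{A singular Bott-Chern formula}

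\subsection{Statement of results}

Embed the surface germ in $\C^M$ with $x=0$, so that $\delta=|z|$. All K\"ahler forms on the germ are uniformly equivalent, and we take $\omega$ to be Euclidean. We say that a metric on $V|_{Y-D}$ has \emph{finite energy} if it is moderate and its curvature is in $L^2(\omega)$. No bound on $\Lambda_\omega\Theta_h$ is assumed, since such a bound does not survive slicing.

\begin{theorem}\label{thm:surface}
If $h$ has finite energy and $h_0$ is smooth on $V$, then $\res(h,h_0)=m(V)$. As currents on $X$,
\[
ch_2(h)-\pi_*ch_2(h_0)=m(V)\,[x]+dd^c\Psi(h,h_0).
\]
\end{theorem}

The proof has three steps.

\begin{lemma}\label{lem:upper}
Let $W$ be flat, with a smooth metric $k$. If $h$ is moderate and $ch_2(h)$ is integrable, then $\res(h,k)\le0$.
\end{lemma}

\begin{lemma}\label{lem:indep}
If $h$ and $h'$ have finite energy, then $\res(h,h')=0$.
\end{lemma}

\begin{lemma}\label{lem:dirichlet}
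Let $W\to Y$ be any bundle, with a smooth metric $k$. There is a finite energy metric $h'$ with $\res(h',k)\ge0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Pull $h$ back to a cover that carries a flat extension. It remains moderate, and $ch_2(h)$ remains integrable. Lemma \ref{lem:upper} and \eqref{eqn:attained} give $\res(h,h_0)\le m(V)$.

For the reverse inequality, let $W$ be an extension of $V$ on $Y$. With $k$ and $h'$ as in Lemma \ref{lem:dirichlet}, Lemma \ref{lem:indep} gives
\[
\res(h,h_0)=\res(h,h')+\res(h',k)+ch_2(W|V)\ge ch_2(W|V).
\]
By Proposition \ref{prop:flat} and \eqref{eqn:attained}, it follows that
\[
\res(h,h_0)\ge m(V)-C\rank V,
\]
where $C$ depends only on $Y$. We remove the error by applying this to $(V\oplus V^*)^{\otimes j}$ with the induced metrics, which still have finite energy. The curvature of $V\oplus V^*$ is trace-free. So both the residue and, by Remark \ref{rem:tensor}, $m$ are multiplied by $2j(2r)^{j-1}$. The rank is $(2r)^j$. Hence $\res(h,h_0)\ge m(V)-Cr/j$, and we let $j\to\infty$.

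By \eqref{eqn:res}, the equation of currents holds on test functions that are constant near $x$. It remains to check it on $f_\epsilon=(1-\theta_\epsilon)(f-f(x))$ in the limit $\epsilon\to0$. These functions tend to zero uniformly, are supported in $\{\delta\le\epsilon\}$, and satisfy $|dd^cf_\epsilon|\le C/\epsilon$. By Lemma \ref{lem:mass}, every term tends to zero.
\end{proof}

\subsection{Proofs of the lemmas}

Lemmas \ref{lem:upper} and \ref{lem:indep} start from the same inequality. Suppose $h=h'e^s$, with $s=0$ outside a compact set. Let $\psi$ be plurisubharmonic, smooth off $D$, and tending to $-\infty$ along $D$. Fix a smooth convex function $\eta$ with $\eta(t)=0$ for $t\le-1$ and $\eta(t)=t$ for $t\ge1$.

The functions $\chi_T=\eta(\psi+T)/T$ are plurisubharmonic and vanish near $D$. Off $D$ they converge boundedly to $1$ as $T\to\infty$. Since $P\ge0$, \eqref{eqn:bc} gives
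\begin{equation}\label{eqn:key}
\res(h,h')=\lim_{T\to\infty}\int\Psi\wedge dd^c\chi_T\le\liminf_{T\to\infty}\int\bigl|\tr(s\Theta_{h'})\wedge dd^c\chi_T\bigr| .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
The residue does not depend on the smooth metric $k$. There is a constant $C_0$, \emph{independent of $k$}, such that $s=\log(k^{-1}h)$ satisfies $|s|\le C_0|\varphi|+C_k$. Given $\epsilon>0$, we first choose $k$ so that
\begin{equation}\label{eqn:small}
\sum_i\bigl\|\Theta_k|_{D_i}\bigr\|_{L^1(D_i)}<\epsilon .
\end{equation}
On each $D_i$ there are metrics $k_i$ with arbitrarily small curvature. They are obtained by applying the Narasimhan-Seshadri theorem to the stable factors and scaling the extension classes.

To match these metrics at a node, replace $k_i$ in a holomorphic frame by $(1-\zeta)k_i+\zeta K$. Here $K$ is a fixed metric on the fiber over the node, and $\zeta$ is a logarithmic cut-off equal to $1$ near it. We can make the support of $\zeta$ and the integral $\int(|\Delta\zeta|+|d\zeta|^2)$ as small as we like. The $L^1$-norm of the curvature then changes arbitrarily little. The matched metrics extend smoothly to $Y$, which gives \eqref{eqn:small}.

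Next choose a continuous positive $(1,1)$-form $\beta$ on $Y$ with
\[
-\beta\,\mathbf I\le\Theta_k\le\beta\,\mathbf I,\qquad \sum_i\int_{D_i}\beta<2\epsilon ,
\]
where the inequalities are in the sense of Griffiths. Near a smooth point of $D$, take $\beta$ slightly larger than $|\Theta_k|$ in the tangential direction and very large in the normal direction. On tiny neighborhoods of the nodes take a fixed multiple of $\tom$. Patch these by a partition of unity.

Apply \eqref{eqn:key} with $\psi=\varphi$. The integrand is at most $C\,T^{-1}|s|\,\beta\wedge dd^c\eta(\varphi+T)$, where $C$ depends only on the rank. The positive currents $dd^c\eta(\varphi+T)$ converge weakly to $dd^c\varphi=\tom+A$. On their support, $T^{-1}|s|\le C_0+o(1)$. Outside any neighborhood of $D$, $T^{-1}|s|\to0$ uniformly. Hence
\[
\res(h,k)\le CC_0\sum_ib_i\int_{D_i}\beta\le2CC_0\,\epsilon\max_ib_i .
\]
Let $\epsilon\to0$.
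\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:indep}]
By symmetry it suffices to show $\res(h,h')\le0$. Assume $s$ has compact support, and put $G=|\Theta_h|+|\Theta_{h'}|\in L^2$. Let $\Delta$ be the Riemannian Laplacian of $X-\{x\}$. By \eqref{eqn:P},
\[
\Delta|s|^2\ge-C|s|G .
\]
Set $u_T=(|z|^2+e^{-T})^{-1}$. Since $\Delta|z|^2=8$ and $|d|z||\le1$, we have $\Delta u_T\le-8e^{-T}u_T^3$. Because $|s|=O(|\log|z||)$, the cut-offs \eqref{eqn:cutoff} justify integration by parts across $x$. The function $I(T)=\int|s|^2u_T^2$ therefore satisfies
\[
4I'(T)=8\int|s|^2e^{-T}u_T^3\le-\int|s|^2\Delta u_T\le C\int|s|Gu_T\le C\|G\|_{L^2}I(T)^{1/2}.
\]
Thus $I(T)^{1/2}\le CT$ for large $T$.

Now apply \eqref{eqn:key} with $\psi=\log|z|^2$. In this case $|dd^c\chi_T|\le Cu_T/T$. Split the integral at $|z|=\epsilon$. The outer part tends to zero, so
\[
\res(h,h')\le C\,\|G\|_{L^2(|z|<\epsilon)}\limsup_{T\to\infty}\frac{I(T)^{1/2}}T\le C\|G\|_{L^2(|z|<\epsilon)} .
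\]
Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dirichlet}]
For small $R$, the set $\pi^{-1}\{|z|\le R\}$ is a compact manifold with boundary. It carries the K\"ahler forms $\omega_\epsilon=\pi^*\omega+\epsilon\tom$. By Donaldson's solution of the Dirichlet problem \cite{Don92}, there are metrics $k_\epsilon$ on $W$ with $\Theta_{k_\epsilon}\wedge\omega_\epsilon=0$ and $k_\epsilon=k$ on the boundary. The function $v_\epsilon=\log\tr(k^{-1}k_\epsilon+k_\epsilon^{-1}k)$ satisfies the standard inequality
\[
dd^cv_\epsilon\wedge\omega_\epsilon\ge-C\,\tom\wedge\omega_\epsilon ,
\]
with $C$ independent of $\epsilon$. By \eqref{eqn:phi}, $v_\epsilon+C\varphi$ is $\omega_\epsilon$-subharmonic. The maximum principle gives $v_\epsilon\le C'-C\varphi$.

Uniformly bounded Hermitian-Einstein metrics satisfy interior estimates to all orders (\cite[Prop.\ 1]{BS}, \cite[App.\ C]{JW}). So a subsequence of the $k_\epsilon$ converges smoothly in the interior, away from $D$, to a moderate metric $h'$. Fix a cut-off $f\ge0$ as in \eqref{eqn:res}. Since $\res(k_\epsilon,k)=0$,
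\[
\int f\,ch_2(k_\epsilon)=\int f\,ch_2(k)+\int\Psi(k_\epsilon,k)\wedge dd^cf .
\]
The right side converges to the same expression with $h'$ in place of $k_\epsilon$. The curvature of $k_\epsilon$ is primitive, so $-ch_2(k_\epsilon)=c_2|\Theta_{k_\epsilon}|^2\omega_\epsilon^2$ with $c_2>0$ a universal constant. Fatou's lemma now shows that $\Theta_{h'}\in L^2(\omega)$ and
\[
\int f\,ch_2(h')\ge\int f\,ch_2(k)+\int\Psi(h',k)\wedge dd^cf .
\]
This says that $\res(h',k)\ge0$.
\end{proof}

\section{Comparison of multiplicities}

\subsection{A slicing lemma}\label{sec:slice}

We return to arbitrary dimension. Embed an open subset of $X$ in $\C^M$, and let $p:\C^M\to\C^{n-2}$ be linear. Write $X_w=X\cap p^{-1}(w)$ and $Y_w=\pi^{-1}(X_w)$. A \emph{transverse slice} to $Z_j$ is a small neighborhood in $X_w$ of a smooth point of $Z_j$ at which $p|_{Z_j}$ is a local isomorphism. ``Almost every'' refers to $w$, for each fixed $p$.

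\begin{lemma}\label{lem:slice}
The limits $m_j(V)$ exist. For almost every $w$, the set $Z\cap X_w$ is discrete, $X_w-Z$ is a smooth surface or empty, and each $x\in Z\cap X_w$ has the following properties.
\begin{enumerate}[(1)]
\item The point $x$ lies on a single $Z_j$, and $X_w$ is a transverse slice there. The germ $(X_w,x)$ is normal, and $Y_w$ resolves it as in Section \ref{sec:germs}.
\item The invariant \eqref{eqn:m} of $V|_{Y_w}$ at $x$ equals $m_j(V)$.
\item A given admissible metric $h$ has finite energy on $(X_w,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Sard's theorem to $Y$, to the strata of $D$, and to the smooth part of $Z$. A countable union of analytic sets of dimension $\le n-3$ has null image under $p$. We may therefore assume that $x$ avoids any prescribed countable family of such sets.

A normal space is Cohen-Macaulay in codimension two. So $(X_w,x)$ is Cohen-Macaulay with at most an isolated singularity, and hence normal. This proves (1).

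Let $G$ be a bundle on $Y$. Off an analytic set of codimension $\ge3$, the following hold at $x$:
\begin{itemize}
\item $R^i\pi_*G=0$ for $i\ge2$;
\item $(\pi_*G)^{**}$ is Cohen-Macaulay of dimension $n$;
\item $R^1\pi_*G$ and $(\pi_*G)^{**}/\pi_*G$ are zero or Cohen-Macaulay of dimension $n-2$.
\end{itemize}
The components of $p-w$ form a regular sequence on these sheaves, hence on $\pi_*G$. They also form one on $G$. The Koszul resolution shows that $R^i\pi_*$ commutes with restriction to the slice. The restriction of $(\pi_*G)^{**}$ is Cohen-Macaulay, so it is the reflexive hull of $\pi_*(G|_{Y_w})$. Since $p-w$ gives coordinates on $Z_j$, the lengths of the two restricted torsion sheaves equal their multiplicities along $Z_j$. Thus $\chi_x(G|_{Y_w})=\chi_j(G)$.

For almost every $w$ this holds for all the bundles $G=S^k(V\oplus V^*)$ at once. By \eqref{eqn:asympt} and Remark \ref{rem:tensor}, the limit \eqref{eqn:mult} exists and equals the invariant of the slice. Every $Z_j$ has transverse slices for a suitable $p$. This proves (2) and the first assertion.

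Finally, let $dV$ be the Euclidean volume form on $\C^{n-2}$. Then $\omega^2\wedge p^*dV\le C\omega^n$, so by Fubini's theorem the curvature is in $L^2$ on almost every slice. Together with Lemma \ref{lem:moderate}, this proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

(1) Existence, rationality and the vanishing criterion follow from Lemma \ref{lem:slice}, Proposition \ref{prop:flat} and \eqref{eqn:attained}.

Pulling $V$ back to a higher resolution changes neither $\pi_*ch_2(V)$ nor the direct images that define $m_j$. Enlarging $Z$ only adds components of multiplicity zero. So it suffices to compare two models $V$ and $W$ on the same $Y$. The second Chern character of the difference class lies in $H^4(Y,Y-D)\simeq H_{2n-4}(D)$. Its image in $H_{2n-4}(Z)$ is a combination of the $[Z_j]$. The coefficient of $[Z_j]$ is the value $ch_2(W|V)$ on a general slice. By \eqref{eqn:m} and additivity of the residue, this value is $m_j(V)-m_j(W)$. Hence the two models give the same class.

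(2) Take $\Psi=\Psi(h,h_0)$. It is integrable by Lemmas \ref{lem:moderate} and \ref{lem:mass}. The constant $(n-2,n-2)$-forms on $\C^M$ are spanned by the forms $p^*dV$. So it suffices to test \eqref{eqn:main} on $\phi=f\,p^*dV$, where $f$ has compact support. Then $dd^c\phi=dd^cf\wedge p^*dV$. By Lemma \ref{lem:slice} and Theorem \ref{thm:surface}, for almost every $w$,
\[
\int_{X_w-Z}\Bigl(f\bigl(ch_2(h)-ch_2(h_0)\bigr)-\Psi\wedge dd^cf\Bigr)=\sum_jm_j(V)\sum_{x\in Z_j\cap X_w}f(x).
\]
All terms are integrable in $w$. Integrating, the right side becomes $\sum_jm_j(V)\int_{Z_j}\phi$, and we obtain \eqref{eqn:main}.

(3) On a slice $\Sigma$ as in Lemma \ref{lem:slice}, Theorem \ref{thm:surface} gives
\[
\int_{\Sigma-Z}f\bigl(ch_2(h)-ch_2(h_i)\bigr)=m_j(V)+\int_\Sigma\Psi(h,h_i)\wedge dd^cf .
\]
The support of $dd^cf$ is a compact subset of $\Sigma-Z$, on which $\Psi(h,h_i)\to0$ uniformly. \qed

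\subsection{Proof of Corollary \ref{cor:main}}

(1) Choose a model $V$ on which the filtration is induced by subbundles. Then $\gr V$ is a model of $\Gr(\F)^{**}$, with the same Chern character as $V$. Put $n_j=m_j(\gr V)-m_j(V)$. By (b) of Section \ref{sec:germs}, these numbers do not depend on the model.

On a general slice, take a flat extension $W'$ of $g^*V$. Blow up so that the filtration induces one of $W'$ by subbundles. Then
\[
d_g\,m(V)=ch_2(W'|g^*V)=ch_2(\gr W'|g^*\gr V)\le d_g\,m(\gr V),
\]
so $n_j\ge0$. The statement about currents follows from \eqref{eqn:main} for $V$ and for $\gr V$, together with the ordinary Bott-Chern formula for the filtration on $Y$.

(2) The sheaf $\Gr(\F)^{**}$ is polystable and has the same determinant as $\F$. By (1),
\[
\widehat\Delta(\F)=\widehat\Delta(\Gr(\F)^{**})+2r\sum_jn_j[Z_j].
\]
Let $h$ be the metric on $\Gr(\F)^{**}$ given by Theorem \ref{thm:chen}. Apply Theorem \ref{thm:main} to $h$ and to $\det h$. It shows that $-r\tr(\Theta^\circ\wedge\Theta^\circ)$ represents $\widehat\Delta(\Gr(\F)^{**})$. Since $\Theta^\circ$ is primitive, $-\tr(\Theta^\circ\wedge\Theta^\circ)\wedge\omega^{n-2}=c_n|\Theta^\circ|^2\omega^n$. This gives the formula.

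(3) In degree zero the whole curvature of the Hermitian-Einstein metric is primitive. Theorem \ref{thm:main} then gives
\[
\hch(\F)\cdot[\omega]^{n-2}=-\frac{c_n}2\int_X|\Theta_h|^2\omega^n .
\]
If this vanishes, then $h$ is flat on $X-Z$. We have $\pi_1(X-Z)=\pi_1(X_{reg})$ and $\F$ is reflexive, so $\F|_{X_{reg}}$ is the associated flat bundle. Conversely, a flat metric is admissible, and so it forces $\hch(\F)\cdot[\omega]^{n-2}=0$. \qed

\end{document}
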